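\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Clusters of Frobenius eigenvalues]{Clusters of Frobenius eigenvalues and the Sato-Tate conjecture for abelian varieties of unitary type}
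\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditional upper bounds toward the Sato-Tate and Lang-Trotter conjectures for absolutely simple abelian varieties, of any dimension $g$, with multiplication by a CM field. Suppose that the field is imaginary quadratic and acts with signature $(g-s,s)$. We show that the proportion of primes at which $w>(g+s)/2$ normalized Frobenius eigenvalues lie in an arc of length $\eps$ is $O(\eps^{(2w-g)/s-1}\log(1/\eps))$. For any CM field, we obtain a power saving for the number of primes at which more than half of the eigenvalues coincide. We use neither automorphy nor a Riemann hypothesis. The proof applies an interpolation determinant to a twisted graph of Frobenius in a vector extension.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety of dimension $g$ over a number field $F$. At each prime $v$ of good reduction, the eigenvalues of Frobenius have absolute value $(Nv)^{1/2}$, and after rescaling they define a conjugacy class in a compact group. The \emph{Sato-Tate conjecture}, in Serre's formulation \cite{Se94}, says that these classes are equidistributed for the Haar measure of a compact group $ST_F(A)$.

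Banaszak and Kedlaya \cite{BK} described this group through an algebraic group over $\Q$, and conjectured that the latter governs the $l$-adic representations of $A$. Cantoral-Farf\'an and Commelin \cite{CC} deduced that conjecture from the Mumford-Tate conjecture. A preprint on the Mumford-Tate conjecture for abelian varieties has just been announced \cite{O}; we have not seen it and do not use it.

Much less is known about the distribution of the classes. For varieties with complex multiplication it is given by Hecke's theorem. The other cases known to us, such as elliptic curves over totally real and CM fields \cite{BLGG, ACC}, rest on potential automorphy. The $l$-adic Chebotarev theorem applies to every $A$, but it detects only algebraic relations among the eigenvalues. It gives no information on whether they are close to one another. Even for an algebraic relation it saves only a power of $\log x$, unless one assumes the generalized Riemann hypothesis \cite{Se81}. The classical example of an unconditional power saving is the bound $O(x^{3/4})$ for the supersingular primes of a non-CM elliptic curve over $\Q$ \cite{El}.

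In this paper we bound the number of primes at which many eigenvalues are close together. We assume that $A$ is absolutely simple and that a CM field $E$ acts on it. If $E\subseteq F$ is imaginary quadratic, of signature $(g-s,s)$, then $ST_F(A)\subseteq U(g)$. In this case we prove an inequality of Brun-Titchmarsh type for the classes with more than $(g+s)/2$ eigenvalues in a short arc (Theorem~\ref{BT}). It follows that no limiting distribution of the Frobenius classes charges the classes with an eigenvalue of such multiplicity. For arbitrary $E$, the Frobenius polynomial over $E$ has degree $e=2g/[E:\Q]$. We show that it has a root of multiplicity $m>e/2$ for only $O(x^{e/2m})$ primes of norm at most $x$ (Theorem~\ref{LT}). The rank of the Sato-Tate group is unrestricted, and $F$ need not be totally real or CM.

These results fall well short of the Sato-Tate conjecture. They are upper bounds, and they concern only the part of the group where more than half of the eigenvalues come together.

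Using the graph of Frobenius as a subvariety of small degree and high contact goes back to Stepanov and Bombieri \cite{Bom}. We twist the graph by an element of $E$ of the same size as Frobenius. The twisted graph has small degree when the eigenvalues cluster, and it lifts to a vector extension with a tangent subspace that does not depend on the prime. The other tools come from transcendence theory. We use Laurent's interpolation determinants \cite{La} and the method of Philippon's zero estimate \cite{Ph}. We also balance the growth of theta functions against $p$-curvature, as in \cite{Ch, Bos}. Xie and Yang \cite{XY} have recently used graphs of endomorphisms of a reduction in another way, to reprove Faltings's isogeny theorem.

The results are stated in \S2. In \S3--\S5 we prepare the vector extension, the zero estimate and the twisted graph. We estimate the determinant in \S6, and in \S7 we deduce the theorems and give examples.

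\section{The Sato-Tate conjecture and the main theorems}

We first fix notation and state the results.

\begin{definition}
Let $E$ be a CM field of degree $2d$ with ring of integers $\cO$. Let $A/F$ be an absolutely simple abelian variety with an embedding $E\subseteq \mathrm{End}_F(A)\otimes\Q$. Write $g=\dim A=de$, and assume that $e\ge2$. After an isogeny we may suppose that $\cO$ acts on $A$. For a prime $v$ of good reduction, let $P_v\in\cO[T]$ be the characteristic polynomial of Frobenius on the $E\otimes\Q_l$-module $V_l(A)$. It has degree $e$.
\end{definition}

\begin{definition}\label{quadratic}
Suppose that $E$ is imaginary quadratic and embeds in $F$. The two eigenspaces of $E$ on $\Lie A$ have dimensions $r\ge s\ge 1$, and $(r,s)$ is the \emph{signature}. The roots of $P_v$, divided by $(Nv)^{1/2}$, are the eigenvalues of a conjugacy class $t_v$ of $U(g)$. Let $S(w,\eps)$ be the set of classes having at least $w$ eigenvalues, counted with multiplicity, in some open arc of length $\eps$.
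\end{definition}

The Sato-Tate group commutes with $E$, so it lies in $U(g)$.

\begin{conjecture}[Sato-Tate]
The classes $t_v$ are equidistributed for the image of the Haar measure of $ST_F(A)$.
\end{conjecture}

\begin{theorem}\label{BT}
In the situation of Definition~\ref{quadratic}, let $(g+s)/2<w\le g$. For $x^{-s/2w}\le\eps\le1/2$ we have
\[
\#\{v:\ Nv\le x,\ t_v\in S(w,\eps)\}\ \ll\ \eps^{(2w-g)/s-1}\,\log(1/\eps)\,\frac{x}{\log x}.
\]
The implied constant does not depend on $x$ or $\eps$.
\end{theorem}

\begin{corollary}\label{limit}
Let $\mu$ be any weak limit, along a sequence $x\to\infty$, of the distributions of the $t_v$ with $Nv\le x$. Then the classes with an eigenvalue of multiplicity greater than $(g+s)/2$ have $\mu$-measure zero.
\end{corollary}

\begin{theorem}\label{LT}
Let $E$ be any CM field and let $e/2<m\le e$. The number of primes $v$ with $Nv\le x$ for which $P_v$ has a root of multiplicity at least $m$ is $O(x^{e/2m})$.
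\end{theorem}

Both theorems will follow from one estimate, in which the center of the cluster is prescribed.

\begin{definition}\label{special}
Let $K\subset\C$ be a finite extension of $F$ containing all conjugates of $E$, and let $\Phi\subset\mathrm{Hom}(E,K)$ be a CM type. For an $E\otimes K$-module $W$, let $W^+$ be the sum of the eigenspaces for $\sigma\in\Phi$, and $W^-$ the sum of the others. From now until the end of \S6 we put
\[
r=\dim(\Lie A_K)^+,\qquad s=\dim(\Lie A_K)^-,
\]
without assuming $r\ge s$. Both numbers are positive, since otherwise $A_\C$ would be isogenous to the $e$-th power of an abelian variety with complex multiplication by $E$. If $E$ is quadratic, put $E_0=E$, embedded in $\C$ by the element of $\Phi$. Otherwise put $E_0=\Q$.

Fix $\beta\ge1$, and let $z\in E_0\otimes\R$ satisfy $1/\beta\le|z|\le1$. A prime $\fp$ of $K$ is \emph{$(z,w,\eps)$-special} if it lies over a prime $v$ of $F$ of good reduction and prime norm $p$, and there is $\psi\in\cO$ with the following properties.
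\begin{itemize}
\item[1.] For each $\sigma:E\to K$ we have $|\sigma(\psi)|\le\beta\sqrt p$, and $\sigma(\psi)\in\fp$ if and only if $\sigma\in\Phi$.
\item[2.] Consider the $g$ pairs $(\sigma,\alpha)$ with $\sigma\in\Phi$ and $\alpha$ a root of $\sigma(P_v)$, counted with multiplicity. At least $w$ of them satisfy $|\alpha-z\sigma(\psi)|\le\eps\sqrt p$.
\end{itemize}
\end{definition}

\begin{proposition}\label{key}
Let $g/2<w\le g$ and $x^{-s/2w}\le\eps\le1/2$. The number of primes $p\le x$ lying below a $(z,w,\eps)$-special prime is
\[
\ll\ x\,\eps^{(2w-g)/s}.
\]
If $E$ is quadratic, this bound may be multiplied by $\log(1/\eps)/\log x$.
\end{proposition}

Here and below, implied constants and constants called $C$ are independent of $x$, $\eps$, $z$ and $\fp$.

\section{A vector extension}

We now introduce the group on which the argument takes place. We work over $K$, and we regard elements of a Lie algebra as invariant vector fields.

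\begin{definition}
Let $A^\natural$ be the universal vector extension of $A$, with vector part $V_0$ \cite{MM}. The ring $\cO$ acts on $A^\natural$. The space $\Lie A^\natural$ is the first de Rham homology of $A$, so it is free over $E\otimes K$. Hence $V_0^+$ has dimension $g-r=s$. Put
\[
G=A^\natural/V_0^-,\qquad V=V_0^+,\qquad \fl=(\Lie G)^- .
\]
Then $G$ is an extension of $A$ by $V$, and $\fl$ maps isomorphically onto $(\Lie A)^-$. Choose a basis $\partial_1,\dots,\partial_s$ of $\fl$. Every regular function on $A^\natural$, and hence on $G$, is constant \cite{Br}.

Choose a symmetric very ample line bundle $L$ on $A$, defined over $F$, whose Rosati involution induces complex conjugation on $E$. (Such polarizations exist over $\overline F$, and one may add up the Galois conjugates.) Choose sections $\theta_0,\dots,\theta_g$ of $L$ such that $\theta_0(0)\ne0$ and $\theta_1/\theta_0,\dots,\theta_g/\theta_0$ are algebraically independent. Write $L_G$ for the pullback of $L$ to $G$.
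\end{definition}

\begin{lemma}\label{nabla}
There are operators $\nabla_1,\dots,\nabla_s$ on $L_G$, and a basis $\ell_1,\dots,\ell_s$ of $V^\vee$, with the following properties.
\begin{itemize}
\item[1.] If $\theta$ is a local generator of $L$, then $\nabla_i(\phi\theta)=(\partial_i\phi+h_i\phi)\theta$, where $h_i(P+t)=h_i(P)+\ell_i(t)$ for $t\in V$.
\item[2.] If $E$ is quadratic, the $\nabla_i$ commute.
\item[3.] Embed $K$ in $\C$ in any way, and represent the sections of $L$ by theta functions, pulled back to $\Lie G_\C$. Then $\nabla_i=\partial_i+\lambda_i$, where $\lambda_i$ is an affine linear function.
\end{itemize}
\end{lemma}

\begin{proof}
1. Pushing out along linear forms gives an $\cO$-equivariant isomorphism $V_0^\vee\to H^1(A,\cO_A)$. It identifies $V^\vee$ with $H^1(A,\cO_A)^+$. For $\partial\in\Lie A$, the local operators on $L$ satisfying the Leibniz rule along $\partial$ form an $\cO_A$-torsor. Up to sign, its class is the image of $\partial$ under the differential $\Lie A\to H^1(A,\cO_A)$ of the polarization. By the choice of $L$, this isomorphism exchanges the $+$ and $-$ parts. So the torsor attached to the image of $\partial_i$ is the pushout of $G$ along a form $\ell_i$, and these forms are a basis. The pullback of the torsor to $G$ has a tautological section, which supplies the functions $h_i$.

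\noindent
2. The commutator $[\nabla_i,\nabla_j]$ is multiplication by a regular function, hence by a constant $\rho$. An operator on $L_G$ satisfying the Leibniz rule along $\partial_i$ is unique up to a constant. So $\rho$ depends only on $L$, and it is additive in tensor products. Take $\omega\in\cO\setminus\Z$. It acts on $\fl$ by $\bar\omega$, so the constant attached to $\omega^*L$ is $\bar\omega^2\rho$. Since $L$ is symmetric, $(\omega^*L)^{2}\cong L^{2\omega\bar\omega}$. Thus $\bar\omega^2\rho=\omega\bar\omega\rho$, and $\rho=0$.

\noindent
3. We have $\nabla_i=\partial_i+\lambda_i$ with $\lambda_i$ entire. The factors of automorphy are exponentials of affine functions, so translation by a period changes $\lambda_i$ by a constant. By part 1, so does translation by an element of $V$. The first derivatives of $\lambda_i$ therefore descend to $A(\C)$, and they are constant.
\end{proof}

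\begin{remark}\label{leading}
For a multi-index $m$ put $\nabla^m=\nabla_1^{m_1}\cdots\nabla_s^{m_s}$. The $\partial_i$ commute with translation by $V$. Hence $\nabla^m\theta_0/\theta_0$ is a polynomial on the fibers of $G\to A$, with leading form $\prod\ell_i^{m_i}$. In this way a fixed line bundle on $A$ provides sections of arbitrarily large degree along $V$.
\end{remark}

\begin{definition}
Put $\cG=G\times A$, $\nu=\dim\cG=2g+s$ and $\kappa=\nu+1$. Regard $\fl$ as a subspace of $\Lie\cG$, and choose a basis $\delta_1,\dots,\delta_{2g}$ of its complement $(\Lie G)^+\oplus\Lie A$. Fix an integer $N_0$ such that $R=\cO_K[1/N_0]$ is unramified over $\Z$ and all of the above data extend over $R$. We require that $A$ extend to an abelian scheme, that the chosen bases remain bases, and that $\theta_0$ be invertible along the zero section.
\end{definition}

\section{Line bundles and a zero estimate}

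We next choose a space of sections on $\cG$ adapted to $z$ and $\eps$, and bound their order of vanishing at the origin. Fix $x,\eps,z,w$ as in Proposition~\ref{key}.

\begin{definition}
Let $c_0,c_1\ge2$ be integers, to be chosen in Lemmas~\ref{gain} and~\ref{injective}. Put
\[
n=\lceil1/\eps\rceil,\qquad Y=\lceil x\eps^{(2w-g)/s}\rceil,\qquad M=c_0nY,\qquad T=c_1M.
\]
The hypothesis on $\eps$ gives
\begin{equation}\label{range}
Y\ge\eps^{-g/s},\qquad\text{and hence}\qquad T\ge n^2 .
\end{equation}
Until $c_0$ and $c_1$ have been chosen, implied constants do not depend on them. Define a Hermitian form of determinant $n^2$ on $\C^2$ by
\[
Q(t_1,t_2)=n\bigl(\eps|t_1|^2+\eps^{-1}|t_2-zt_1|^2\bigr).
\]
It satisfies $|t|^2\ll Q(t)\ll n^2|t|^2$.
\end{definition}

\begin{lemma}\label{reduce}
There are independent linear forms $f_1,f_2$, with coefficients in the integers of $E_0$, and positive integers $D_1,D_2$ such that
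\[
Q':=|t_1|^2+D_1|f_1|^2+D_2|f_2|^2\ \asymp\ Q,\qquad D_1D_2\asymp n^2 .
\]
\end{lemma}

\begin{proof}
Put $\|f\|^2=\max|f|^2/Q$. This form has determinant $n^{-2}$, and $\|t_1\|,\|t_2\|\ll1$. Minkowski's second theorem gives independent integral forms with $\|f_1\|\,\|f_2\|\ll n^{-1}$ and $\|f_j\|\ll1$. Take $D_j=\lceil\|f_j\|^{-2}\rceil$. Then $Q'\ll Q$ and $\det Q'\ge D_1D_2\gg\det Q$, which implies both assertions.
\end{proof}

\begin{definition}\label{columns}
View $t_1,f_1,f_2$ as homomorphisms $A^2\to A$, and put
\[
\cL=t_1^*L\otimes f_1^*L^{D_1}\otimes f_2^*L^{D_2}.
\]
We use the same letter for its pullback to $\cG$. On $\cG$, consider the sections
\begin{equation}\label{sections}
\nabla^m\theta_0\cdot f_1^*\Theta_1\cdot f_2^*\Theta_2,\qquad|m|\le M,
\end{equation}
where $\Theta_j$ is a monomial of degree $D_j$ in $\theta_0,\dots,\theta_g$. They are linearly independent, by Remark~\ref{leading} and because $(f_1,f_2)$ is an isogeny. Their number is
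\begin{equation}\label{N}
N\asymp M^sn^{2g}.
\end{equation}
\end{definition}

\begin{remark}\label{degrees}
The numerical class of $\cL$ on $A^2$ depends linearly on the form $Q'$, and positive semidefinite forms give nef classes. Moreover $\chi(\cL)=\chi(L)^2(\det Q')^g$.

Let $\overline\cG$ be the $\mathbb P^s$-bundle over $A^2$ which compactifies $\cG$, and let $\xi$ be the divisor at infinity. Translations extend to $\overline\cG$ and preserve $\xi$. The underlying vector bundle is an extension of trivial bundles, so $\xi$ is nef and $\xi^{s+1}$ is numerically trivial. Thus $\Lambda=\cL(M\xi)$ is ample, and the sections \eqref{sections} extend to sections of $\Lambda$. We have
\begin{equation}\label{total}
(\Lambda^\nu)\ll M^sn^{2g}.
\end{equation}
Let $H\subseteq\cG$ be a connected subgroup with image $B\subseteq A^2$, and put $u=\dim(H\cap V)$. Expanding $(\cL+M\xi)^{\dim H}$ and keeping one term gives
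\begin{equation}\label{degH}
(\Lambda^{\dim H}\cdot\overline H)\ \ge\ M^u\,(\cL^{\dim B}\cdot B).
\end{equation}
\end{remark}

Define the \emph{order} of a function $\phi$ at a point of $\cG$ to be the least value of $|a|/T+|b|/n$ for which $\partial^a\delta^b\phi$ is nonzero there. This is a valuation, so it also makes sense for sections of line bundles. The proof of the next lemma follows the method of \cite{Ph}.

\begin{lemma}\label{zero}
Suppose that a nonzero section $\phi$ of $\Lambda$ has order at least $\kappa$ at $0$. Then $\cG_\C$ has a connected subgroup $H$ of codimension $c\ge1$ such that
\[
T^in^{c-i}\,(\Lambda^{\dim H}\cdot\overline H)\ \le\ 2^\nu(\Lambda^\nu),
\]
where $i$ is the dimension of the image of $\fl$ in $\Lie(\cG/H)$.
\end{lemma}

\begin{proof}
Let $Z_k\subsetneq\cG$ be the closed set where $\phi$ has order at least $k$. We have $Z_1\supseteq\dots\supseteq Z_{\nu+1}\ni0$. So for some $k$, the sets $Z_k$ and $Z_{k+1}$ share an irreducible component $Z$. Let $H$ be the identity component of the stabilizer of $Z$, and put
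\[
\mathcal T=\{P:\ P+Z\subseteq Z_k\}.
\]
If $\mathcal T'$ is irreducible and $H\subseteq\mathcal T'\subseteq\mathcal T$, then $\mathcal T'+Z$ is an irreducible subset of $Z_k$ containing $Z$, so it equals $Z$. Hence $H$ is a component of $\mathcal T$.

Locally, $\mathcal T$ is defined by the functions $P\mapsto\partial^a\delta^b\phi(P+y)$, with $y\in Z$ and $|a|/T+|b|/n<k$. They have order at least $1$ at every point of $H$, because $Z\subseteq Z_{k+1}$. We claim that the ideal which they generate is generated by global sections of $\Lambda^2$.

Write $\tau_y$ for translation by $y$. The theorem of the square gives isomorphisms $\tau_y^*\Lambda\otimes\tau_{-y}^*\Lambda\cong\Lambda^2$, which locally in $y$ may be chosen regularly. For a section $\phi'$ of $\Lambda$, the map $y\mapsto\tau_y^*\phi\otimes\tau_{-y}^*\phi'$ then takes values in $H^0(\overline\cG,\Lambda^2)$, and so do its derivatives in $y$. We may choose $\tau_{-y}^*\phi'$ to be nonzero at any given point of $\cG$. The claim now follows from the Leibniz rule.

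Take $c$ general linear combinations of these global sections. Then $\overline H$ is a component of their intersection, of multiplicity $\mu$ say. B\'ezout's inequality \cite[Example~12.3.1]{Fu} gives
\[
\mu\,(\Lambda^{\dim H}\cdot\overline H)\le2^c(\Lambda^\nu).
\]
Choose $i$ of the $\partial$'s and $c-i$ of the $\delta$'s which span a complement of $\Lie H$. We compute $\mu$ on the corresponding analytic slice through a general point of $H$, in exponential coordinates. Replace the first $i$ coordinates by their $n$-th powers and the others by their $T$-th powers. This substitution has degree $n^iT^{c-i}$, and after it each of the $c$ equations vanishes to ordinary order at least $nT$. Therefore $\mu\ge(nT)^c/(n^iT^{c-i})=T^in^{c-i}$.
\end{proof}

\begin{lemma}\label{injective}
There are $\eps_0>0$ and $c_1$, independent of $c_0$, with the following property. If $\eps\le\eps_0$, then every nonzero section of $\Lambda$ has order less than $\kappa$ at $0$.
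\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{zero}, \eqref{total} and \eqref{degH} give a proper subgroup $H$ with
\begin{equation}\label{obstruction}
T^in^{c-i}M^u\,(\cL^{\dim B}\cdot B)\ \ll\ M^sn^{2g}.
\end{equation}

Suppose first that $B$ projects to zero in the first factor. Since $A$ is absolutely simple, $B$ is $0$ or $0\times A$. In both cases $i=s$, and $(\cL^{\dim B}\cdot B)\gg n^{\dim B}$ because $Q(0,1)\ge n$. As $M\ge n$, the left side of \eqref{obstruction} is $\gg T^sn^{2g}$. This is impossible for large $c_1$.

Suppose next that $B$ maps onto the first factor. The cokernel of $H\to G$ is then a vector group, so it is trivial. Hence $G/(H\cap V)$ is a quotient of $B$, and therefore $V\subseteq H$. Since $H\ne\cG$, we get $u=s$ and $\dim B=c=g$.

If $B=A\times0$, then $(\cL^g\cdot B)\gg Q(1,0)^g\gg(n/\eps)^g$. So \eqref{obstruction} gives $\eps\gg1$, which is excluded for small $\eps_0$.

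If $B\ne A\times0$, then $B$ maps isogenously to the second factor, and so $i=s$. Now \eqref{obstruction} gives $(T/n)^s\ll n^g$. By \eqref{range} we have $(T/n)^s\gg c_1^sn^g$, so this too is impossible for large $c_1$.
\end{proof}

\section{The twisted graph of Frobenius}

We now explain what a special prime does to the geometry of $\cG$. Let $\fp\nmid N_0$ be special, with residue field $k$ of characteristic $p\le x$.

\begin{proposition}\label{graph}
The group $\cG_k$ contains an abelian variety $\Gamma$ of dimension $g$ such that
\[
\fl_k\subseteq\Lie\Gamma,\qquad h^0(\Gamma,\cL)\ll n^gY^s .
\]
\end{proposition}

\begin{proof}
Let $\psi$ be as in Definition~\ref{special}. Modulo $\fp$, it acts as zero on the $+$ parts and invertibly on the $-$ parts. In particular $\psi:G_k\to G_k$ kills $V_k$, so it factors through a homomorphism $\tilde\psi:A_k\to G_k$. The differential of $\tilde\psi$ has kernel $(\Lie A_k)^+$ and image $\fl_k$. Let $\pi$ be the endomorphism of $A_k$ induced by the Frobenius of $A_v/\mathbb F_p$. Let $\Gamma$ be the image of
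\[
\gamma=(\tilde\psi,\pi):A_k\longrightarrow G_k\times A_k .
\]
Since $d\pi=0$, the image of $d\gamma$ is $\fl_k$. The kernel of $\gamma$ lies in $\ker\pi$, so it has height one. Its Lie algebra has dimension $r$, so its order is $p^r$.

The polarization of $\gamma^*\cL$ is that of $L$ composed with
\[
\psi^\dagger\psi+\sum_{j=1,2}D_j\,f_j(\psi,\pi)^\dagger f_j(\psi,\pi).
\]
Here $\dagger$ is the Rosati involution, which is complex conjugation on $E[\pi]$. The eigenvalues of this endomorphism are the $g$ numbers $Q'(\sigma(\psi),\alpha)$, each taken twice. Hence
\[
h^0(\Gamma,\cL)=p^{-r}\chi(L)\prod_{(\sigma,\alpha)}Q'(\sigma(\psi),\alpha).
\]
By Lemma~\ref{reduce} and Definition~\ref{special}, every factor of the product is $\ll np/\eps$, and $w$ of them are $\ll np\eps$. So $h^0(\Gamma,\cL)\ll n^gp^s\eps^{2w-g}\le n^gY^s$.
\end{proof}

\section{An interpolation determinant}

In this section we prove Proposition~\ref{key}. We assume until the final proof that $\eps\le\eps_0$.

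\begin{definition}
Divide the sections \eqref{sections} by $t_1^*\theta_0\cdot f_1^*\theta_0^{D_1}\cdot f_2^*\theta_0^{D_2}$. This gives $N$ functions $\phi$ which are regular along the zero section over $R$. Form the matrix with entries
\[
\partial^a\delta^b\phi(0)\in R,\qquad|a|\le\kappa T,\quad|b|\le\kappa n,
\]
whose columns are indexed by $\phi$ and whose rows are indexed by $(a,b)$. It has rank $N$ by Lemma~\ref{injective}. List the rows by increasing $|a|+|b|$, and select each row that is independent of the earlier ones. Let $\Delta\ne0$ be the determinant of the $N$ selected rows. Put
\[
W=\sum_{\text{selected rows}}|a|\ +\sum_{\text{columns}}|m|\ \ll\ NT.
\]
\end{definition}

\begin{remark}\label{rows}
Any row which precedes a selected row is a combination of the selected rows which precede it. So $\Delta$ is unchanged if we add to each row a combination of earlier rows, with coefficients in any extension of $K$.
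\end{remark}

We estimate $\Delta$ at the special primes first.

\begin{lemma}\label{gain}
For a suitable $c_0$, every special prime $\fp\nmid N_0$ of residue characteristic $p\le x$ satisfies $\ord_\fp\Delta\ge nN$.
\end{lemma}

\begin{proof}
Let $\cI$ be the ideal of $\Gamma$ in the model of $\cG$ over $R_\fp$. It contains the uniformizer $p$. The conormal bundle of the subgroup $\Gamma$ in $\cG_k$ is trivial. Hence $\cI/\cI^2$ is an extension of trivial bundles, of rank $g+s+1$, and $\cI^j/\cI^{j+1}$ is its $j$-th symmetric power.

Let $S$ be the free $R_\fp$-module spanned by the sections \eqref{sections}. Let $S'\subseteq S$ consist of the sections which lie in $\cI^{2\kappa n}\cL$. By Proposition~\ref{graph} and \eqref{N},
\[
\mathrm{length}(S/S')\ \ll\ n^{g+s+1}h^0(\Gamma,\cL)\ \ll\ n^{2g+1}(nY)^s\ \ll\ c_0^{-s}nN.
\]
We fix $c_0$ so that this length is at most $nN$.

Each $\partial_i$ is tangent to $\Gamma$ modulo $\fp$, so it preserves $\cI$ and its powers. Each $\delta_j$ lowers the power of $\cI$ by at most one. Evaluation at $0$ maps $\cI$ into $pR_\fp$. Thus every row maps $S'$ into $p^{\kappa n}R_\fp$, and
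\[
\ord_\fp\Delta\ \ge\ \kappa nN-\mathrm{length}(S/S')\ \ge\ nN.\qedhere
\]
\end{proof}

From now on $c_0$ and $c_1$ are fixed, so that $T\asymp nY$.

\begin{lemma}\label{size}
There is a positive integer of size $\exp(O(NT))$ whose product with $\Delta$ is an algebraic integer. For every embedding of $K$ in $\C$,
\[
\log|\Delta|\le\tfrac12W\log T+O(NT\log n).
\]
\end{lemma}

\begin{proof}
Choose affine neighborhoods of the origin in $G$ and in $A$ on which $\theta_0$ is invertible. Choose generators of their coordinate rings, including the $\nabla_i\theta_0/\theta_0$ and the $\theta_i/\theta_0$. The basic vector fields send these generators to fixed polynomials in them, and the $f_j$ have integral coefficients. So each entry is a polynomial of degree $O(T+D_1+D_2)=O(T)$ in the values of the generators at $0$. Its coefficients have a denominator dividing an $O(T)$-th power of a fixed integer. This proves the first assertion.

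For the second, use theta functions on $\Lie\cG_\C$, normalized by $\theta_0(0)=1$. By Remark~\ref{rows} and the Leibniz rule, we may replace the functions $\phi$ by the entire functions \eqref{sections}. We have $|\theta_i(t)|\le\exp(C+C|t|^2)$.

Start on the polydisc of radius $2\sqrt T$, and reduce the radius by $1/\sqrt T$ at each application of a $\nabla_i$. Since $|m|\le T$, Cauchy's inequality and Lemma~\ref{nabla} show that
\[
|\nabla^m\theta_0|\le(C\sqrt T)^{|m|}\exp(CT)
\]
on the polydisc of radius $\sqrt T$. On the polydisc of radius $\sqrt T/n\ge1$, the other two factors of \eqref{sections} are at most $\exp(CT)$, because $Q'\ll n^2|t|^2$. Cauchy's inequality on this smaller polydisc bounds the entry in row $(a,b)$ by
\[
a!\,b!\,(n/\sqrt T)^{|a|}(C\sqrt T)^{|m|}\exp(CT)\ \le\ T^{(|a|+|m|)/2}\exp(O(T\log n)).
\]
Now expand the determinant, and note that $\log N!\ll NT$.
\end{proof}

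When $E$ is quadratic, the small primes which split in $E$ cancel the term $\frac12W\log T$. This is what allows $\eps$ to stay fixed in Theorem~\ref{BT}.

\begin{lemma}\label{split}
Let $E$ be quadratic, let $q\nmid N_0$ be a rational prime which splits in $E$, and let $\fq$ be a prime of $K$ above $q$. Then $\ord_\fq\Delta\ge W/q-O(nN)$, uniformly in $q$.
\end{lemma}

\begin{proof}
Work over the completion $\widehat R$ of $R$ at $\fq$. The ring $\cO\otimes\Z_q=\Z_q\times\Z_q$ acts on the formal group of $G$, and its idempotents split off a formal subgroup $\mathfrak L$ with Lie algebra $\fl$. Thus $\mathfrak L$ is a direct factor of the formal group of $\cG$. Write the coordinate ring of the latter as $\mathcal R=\widehat R[[y,u]]$, where $y$ denotes coordinates on $\mathfrak L$ and $u$ coordinates on the complementary factor. The $\partial_i$ are $\widehat R[[u]]$-linear. Put $\fn=(q,u)\mathcal R$.

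Modulo $q$, the operator $\partial_i^q$ is an invariant vector field on $\mathfrak L$. So there are $c_{ij}\in\widehat R$ such that
\[
X_i=\partial_i^q-\sum_jc_{ij}\partial_j
\]
maps $\mathcal R$ into $q\mathcal R$. By Jacobson's formula, the operator $\nabla_i^q-\sum_jc_{ij}\nabla_j$ is, modulo $q$, multiplication by a regular function $\Psi_i$ on the whole special fiber of $G$. Locally
\[
\Psi_i=h_i^q+\partial_i^{q-1}h_i-\sum_jc_{ij}h_j .
\]
Hence $\Psi_i(P+t)-\Psi_i(P)=\ell_i(t)^q-\sum_jc_{ij}\ell_j(t)$ for $t\in V$.

Choose $\omega\in\cO$ with $\omega\equiv1$ and $\bar\omega\equiv0$ modulo $\fq$. On the special fiber, $\omega$ is the identity on $V$. So $\Psi_i\circ\omega-\Psi_i$ descends to $A$, and as it vanishes at $0$ it is zero. On the special fiber of $\mathfrak L$ the map $\omega$ has zero differential, so its iterates tend to zero. Hence $\Psi_i$ is constant there.

Trivialize $L_G$ by $\theta_0$. We have shown that for a suitable $c_{i0}\in\widehat R$, the operator
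\[
X_i'=\nabla_i^q-\sum_jc_{ij}\nabla_j-c_{i0}
\]
maps $\mathcal R$ into $\fn$. Since $X_i$ and $X_i'$ are $\widehat R[[u]]$-linear, it follows that
\[
X_i\fn^k\subseteq q\fn^k,\qquad X_i'\fn^k\subseteq\fn^{k+1}\qquad(k\ge0).
\]

In each row replace $\partial_i^{a_i}$ by $X_i^{\lfloor a_i/q\rfloor}\partial_i^{a_i-q\lfloor a_i/q\rfloor}$. By Remark~\ref{rows}, this does not change $\Delta$. In each column replace $\nabla_i^{m_i}$ in the same way, using $X_i'$. As the $\nabla_i$ commute, this is a unipotent change of the columns. Each $\delta_j$ maps $\fn^k$ into $\fn^{k-1}$. So the new entries have valuation at least
\[
\sum_i\lfloor a_i/q\rfloor+\sum_i\lfloor m_i/q\rfloor-|b|\ \ge\ \frac{|a|+|m|}q-2s-\kappa n,
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
We first bound the number $J$ of primes $x/2<p\le x$, not dividing $N_0$, which lie below a special prime. If $\eps>\eps_0$, Chebyshev's bound suffices. Otherwise the product formula for $\Delta$, together with Lemmas~\ref{gain} and~\ref{size}, gives
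\[
J\,nN\log x\ \ll\ NT\log T .
\]
Since $\log T\ll\log x$, we obtain $J\ll Y$.

Suppose that $E$ is quadratic. In the product formula we may also use Lemma~\ref{split} at the split primes $q\le Y/4$, since $Y/4\le x/2$. Mertens's theorem for primes in arithmetic progressions gives
\[
\sum_{q\le Y/4,\ q\nmid N_0,\ q\text{ split}}\frac{\log q}q=\tfrac12\log Y+O(1).
\]
Also $\sum_{q\le Y}\log q\ll Y$. So these primes contribute at least
\[
[K:\Q]\bigl(\tfrac12W\log Y-O(NT)\bigr).
\]
Since $\log T=\log Y+O(\log n)$, we now get $J\,nN\log x\ll NT\log n$. That is, $J\ll Y\log(1/\eps)/\log x$.

Finally we sum over the intervals $(X/2,X]$ with $X=x/2^j$. Those with $X\ge\eps^{-2w/s}$ give the stated bounds. For smaller $X$, a special prime remains special when $\eps$ is enlarged to $X^{-s/2w}$, so the interval contains $O(X^{g/2w})$ of our primes. These intervals contribute $O(\eps^{-g/s})$ in all. This is within both bounds, because $x\ge\eps^{-2w/s}$.
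\end{proof}

\section{Proofs of the theorems and some examples}

It remains to produce the elements $\psi$. Only $O(x^{1/2})$ primes of $F$ of norm at most $x$ have degree greater than one, and this is within the bounds of both theorems. So we consider only primes $v$ of large prime norm $p$.

\begin{proof}[Proof of Theorem~\ref{BT}]
We may assume that $\eps\le1/4$. Choose $\Phi=\{\sigma\}$ so that $(\Lie A)^-$ is the smaller eigenspace. Since $\sigma(E)\subseteq F$, the prime $\mathfrak a=\sigma^{-1}(v)$ of $E$ has norm $p$. By Minkowski's theorem it contains an element $\psi$ of norm $kp$ with $1\le k\le\beta^2$, where $\beta$ depends only on $E$. For large $p$ we have $\psi\notin\bar{\mathfrak a}$.

The numbers $\alpha/\sigma(\psi)$ lie on the circle of radius $k^{-1/2}$. On each of these finitely many circles, choose $O(1/\eps)$ points at angular spacing at most $\eps$. If $t_v\in S(w,\eps)$, then any prime of $K$ above $v$ is $(z,w,2\eps)$-special for one of the chosen points $z$. Now add up the bounds of Proposition~\ref{key}.
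\end{proof}

\begin{proof}[Proof of Corollary~\ref{limit}]
The set $S(w,\eps)$ is open. So Theorem~\ref{BT} and the prime ideal theorem give
\[
\mu(S(w,\eps))\ll\eps^{(2w-g)/s-1}\log(1/\eps).
\]
The exponent is positive when $w>(g+s)/2$, and we let $\eps$ tend to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{LT}]
A root $\psi$ of multiplicity greater than $e/2$ is unique, so it lies in $\cO$. It satisfies $\psi\bar\psi=p$. Let $\fp$ be a prime of $K$ above $v$. Since $p$ is unramified in $K$, the embeddings $\sigma$ with $\sigma(\psi)\in\fp$ form a CM type $\Phi$. For this type, $\fp$ is $(1,dm,\eps)$-special for every $\eps$. Apply Proposition~\ref{key} to each of the finitely many types, with $w=dm$ and $\eps=x^{-s/2w}$. The bound is $O(x^{g/2w})=O(x^{e/2m})$.
\end{proof}

\begin{corollary}
In the situation of Definition~\ref{quadratic}, suppose that $r>s$ and that the $3$-torsion of $A$ is rational over $F$. Then $A_v$ is geometrically isogenous to a power of an elliptic curve for only $O(x^{(r+s)/2r})$ primes with $Nv\le x$.
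\end{corollary}

\begin{proof}
The eigenvalues of Frobenius are congruent to $1$ modulo $3$, so no quotient of two of them is a nontrivial root of unity. At the primes in question they therefore take at most two values, $\alpha$ and $\bar\alpha$. Let $\mathfrak a$ be the prime of $E$ above $p$ for which the $p$-divisible group $A_v[\mathfrak a^\infty]$ has dimension $r$. Then $\ord_{\mathfrak a}P_v(0)=r$.

If $\alpha\notin E$, then $P_v$ is a power of $(T-\alpha)(T-\bar\alpha)$. This gives $P_v(0)=p^{g/2}$ and $r=s$, contrary to the hypothesis. So $\alpha$ and $\bar\alpha$ generate the two primes of $E$ above $p$, and one of them is a root of multiplicity $r$. Apply Theorem~\ref{LT}.
\end{proof}

\begin{remark}
Let $F$ contain the cube roots of unity. Let $A$ be the Jacobian of $y^3=f(t)$, where $f$ is separable of degree $g+1$ prime to $3$, and assume that $A$ is absolutely simple. Then $s=\lfloor(g+1)/3\rfloor$.

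For a Picard curve we have $g=3$. The three normalized eigenvalues lie in an arc of length $\eps$ for a set of primes of upper density $O(\eps^2\log(1/\eps))$. The cubic $P_v$ has a repeated root for $O(x^{3/4})$ primes of norm at most $x$.

For $g=4$, three of the four eigenvalues lie in an arc of length $\eps$ for a set of upper density $O(\eps\log(1/\eps))$. They coincide for $O(x^{2/3})$ primes of norm at most $x$.
\end{remark}

\begin{remark}
When $s=1$ and $w=g\ge3$, the exponent $g-1$ in Theorem~\ref{BT} is the best possible in this generality. Indeed, take $A$ of signature $(g-1,1)$ with complex multiplication defined over $F$. Then $ST_F(A)$ is a commutative subgroup of $U(g)$, and it contains the scalars because $r\ne s$. By Hecke's theorem, the primes with $t_v\in S(g,\eps)$ have lower density $\gg\eps^{g-1}$.

When $ST_F(A)=U(g)$, the Sato-Tate conjecture predicts the much larger exponent $w^2-1$. Our method gives nothing for $w\le g/2$, since the degree of the twisted graph then no longer decreases with $\eps$.
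\end{remark}

\begin{thebibliography}{BLGG}

\bibitem[ACC+]{ACC} P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor and J. Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. \textbf{197} (2023).

\bibitem[BK]{BK} G. Banaszak and K. S. Kedlaya, \emph{An algebraic Sato-Tate group and Sato-Tate conjecture}, Indiana Univ. Math. J. \textbf{64} (2015).

\bibitem[BLGG]{BLGG} T. Barnet-Lamb, T. Gee and D. Geraghty, \emph{The Sato-Tate conjecture for Hilbert modular forms}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem[Bom]{Bom} E. Bombieri, \emph{Counting points on curves over finite fields (d'apr\`es S. A. Stepanov)}, S\'eminaire Bourbaki 1972/73, expos\'e 430.

\bibitem[Bos]{Bos} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001).

\bibitem[Br]{Br} M. Brion, \emph{Anti-affine algebraic groups}, J. Algebra \textbf{321} (2009).

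\bibitem[CC]{CC} V. Cantoral-Farf\'an and J. Commelin, \emph{The Mumford-Tate conjecture implies the algebraic Sato-Tate conjecture of Banaszak and Kedlaya}, Indiana Univ. Math. J. \textbf{71} (2022).

\bibitem[Ch]{Ch} D. V. Chudnovsky and G. V. Chudnovsky, \emph{Pad\'e approximations and Diophantine geometry}, Proc. Nat. Acad. Sci. USA \textbf{82} (1985).

\bibitem[El]{El} N. D. Elkies, \emph{Distribution of supersingular primes}, Ast\'erisque \textbf{198--200} (1991).

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[La]{La} M. Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque \textbf{198--200} (1991).

\bibitem[MM]{MM} B. Mazur and W. Messing, \emph{Universal extensions and one dimensional crystalline cohomology}, Lecture Notes in Math. 370, Springer, 1974.

\bibitem[O]{O} OpenAI, \emph{The Mumford-Tate conjecture for abelian varieties}, preprint, December 11, 2026, as cited in arXiv:2612.21001.

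\bibitem[Ph]{Ph} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France \textbf{114} (1986).

\bibitem[Se81]{Se81} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES \textbf{54} (1981).

\bibitem[Se94]{Se94} J.-P. Serre, \emph{Propri\'et\'es conjecturales des groupes de Galois motiviques et des repr\'esentations $l$-adiques}, Proc. Sympos. Pure Math. \textbf{55}, Part 1, 1994.

\bibitem[XY]{XY} J. Xie and Z. Yang, \emph{Faltings' isogeny theorem via equidistribution}, arXiv:2609.10302.

\end{thebibliography}

\end{document}
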